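# A sharp lower bound for the mean rank of Hasse–Witt matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an abelian variety of dimension $g$ over a number field, and let $r_{\mathfrak p}$ be the rank of the Hasse–Witt matrix of $A$ at a prime $\mathfrak p$ of good reduction. We prove that
$$\sum_{\mathrm N\mathfrak p\le x}r_{\mathfrak p}\frac{\log \mathrm N\mathfrak p}{\mathrm N\mathfrak p}\ge\frac g2\log x-O(\log\log x),$$
and that the constant $g/2$ is best possible for every $g$. In particular, the reduction of $A$ has $a$-number at most $g/2$ for a positive proportion of primes. This is a partial result towards Serre's conjecture on ordinary primes. We also give a refinement for abelian varieties with extra endomorphisms.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$. For a prime $\mathfrak p$ of good reduction with residue characteristic $p$, let $A_{\mathfrak p}$ be the reduction. The $p$th power $\xi^{[p]}$ of an invariant derivation $\xi$ of $A_{\mathfrak p}$ is again an invariant derivation. We denote by $r_{\mathfrak p}$ the rank of the $p$-linear map $\xi\mapsto\xi^{[p]}$ on $\operatorname{Lie}A_{\mathfrak p}$. This is also the rank of the Hasse–Witt matrix and of the Cartier operator, and $g-r_{\mathfrak p}$ is the $a$-number of $A_{\mathfrak p}$. The reduction is ordinary if and only if $r_{\mathfrak p}=g$.

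A conjecture attributed to J.-P. Serre predicts that $r_{\mathfrak p}=g$ for a set of primes of positive density. The case $g=1$ is classical. In 1982 A. Ogus [11] showed that if $g\ge2$, then $A_{\mathfrak p}$ has $p$-rank at least 2 for a set of primes of positive density. For those primes
$$r_{\mathfrak p}\ge2.\tag{1.1}$$
This settles the case $g=2$, in which W. Sawin [14] later found the exact density. R. Noot [10], R. Pink [13] and F. Fité [5] proved the conjecture for certain abelian varieties with small monodromy group or with extra endomorphisms. For a general abelian variety we know of no published bound better than (1.1), however large $g$ may be.

Here we replace 2 by $g/2$, and we determine the least possible mean value of $r_{\mathfrak p}$. All sums over $\mathfrak p$ below are restricted to primes of good reduction. We put
$$w(\mathfrak p)=\frac{\log \mathrm N\mathfrak p}{\mathrm N\mathfrak p},$$
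so that Mertens' theorem for $K$ reads
$$\sum_{\mathrm N\mathfrak p\le x}w(\mathfrak p)=\log x+O(1)\qquad(x\ge1).\tag{1.2}$$

**Theorem 1.1.** *Let $A$ be an abelian variety of dimension $g$ over a number field $K$. There is a constant $C$ such that*
$$\sum_{x/\lambda<\mathrm N\mathfrak p\le x}r_{\mathfrak p}\,w(\mathfrak p)\ge\frac g2\log\lambda-C\log\log\lambda\qquad\text{whenever }3\le\lambda\le x.\tag{1.3}$$

*Remark* 1.1. (a) The constant $g/2$ cannot be increased. Let $E/\mathbb Q$ be the curve $y^2=x^3-x$. Its Hasse invariant is $\pm\binom{(p-1)/2}{(p-1)/4}\not\equiv0\pmod p$ if $p\equiv1\pmod 4$, and it is $0$ if $p\equiv3\pmod 4$. For $A=E^g$ the left side of (1.3) is therefore $\frac g2\log\lambda+O(1)$.

(b) Theorem 1.1 falls short of Serre's conjecture, which we do not prove. It also gives no new bound for the $p$-rank, which is the rank of a high iterate of $\xi\mapsto\xi^{[p]}$.

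**Corollary 1.1.** *Let $h$ be an integer with $0\le h<g/2$. Then*
$$\liminf_{x\to\infty}\frac1{\log x}\sum_{\substack{\mathrm N\mathfrak p\le x\\ r_{\mathfrak p}>h}}w(\mathfrak p)\ge\frac{g-2h}{2g-2h}.\tag{1.4}$$
*Moreover, for all large $x$ we have*
$$\#\{\mathfrak p:\ \mathrm N\mathfrak p\le x,\ r_{\mathfrak p}\ge g/2\}\gg\frac x{\log x}.\tag{1.5}$$

For hyperelliptic curves the result takes an elementary form.

**Corollary 1.2.** *Let $f\in\mathbb Z[X]$ have degree $2g+1$ or $2g+2$ and no repeated roots, where $g\ge1$. For an odd prime $p$, let $c_p(n)$ be the coefficient of $X^n$ in $f(X)^{(p-1)/2}$. Then the matrix $(c_p(ip-j))_{1\le i,j\le g}$ has rank at least $g/2$ modulo $p$ for a positive proportion of primes $p$.*

Theorem 1.1 is a special case of a result which takes endomorphisms into account. Let $F$ be a subfield of $K$, and let $\iota:F\to\operatorname{End}_K(A)\otimes\mathbb Q$ be a ring homomorphism with $\iota(1)=1$. Choose $\gamma$ with $F=\mathbb Q(\gamma)$ and $\iota(\gamma)\in\operatorname{End}_K(A)$, and put
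$$V=\ker\big(\iota(\gamma)-\gamma\mid\operatorname{Lie}A\big),\qquad V_{\mathfrak p}=\ker\big(\iota(\gamma)-\gamma\mid\operatorname{Lie}A_{\mathfrak p}\big).$$
If $\mathfrak p$ has residue degree one, then $\xi\mapsto\xi^{[p]}$ is a linear endomorphism of $V_{\mathfrak p}$, and we denote its rank by $\rho_{\mathfrak p}$. Changing $\gamma$, or changing $(A,\iota)$ by an isogeny, affects only finitely many $\rho_{\mathfrak p}$.

**Theorem 1.2.** *With the above notation, let $v=\dim_KV$. There is a constant $C$ such that*
$$\sum_{\substack{x/\lambda<\mathrm N\mathfrak p\le x\\ \deg\mathfrak p=1}}\rho_{\mathfrak p}\,w(\mathfrak p)\ge\frac{[F:\mathbb Q]\,v^2}{2g}\log\lambda-C\log\log\lambda\qquad\text{whenever }3\le\lambda\le x.\tag{1.6}$$

**Corollary 1.3.** *Suppose that an imaginary quadratic field $F\subseteq K$ acts on $A$ over $K$ with signature $(s,t)$, where $s+t=g$. Then*
$$\sum_{\mathrm N\mathfrak p\le x}(g-r_{\mathfrak p})\,w(\mathfrak p)\le\frac{2st}{s+t}\log x+O(\log\log x).\tag{1.7}$$

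*Remark* 1.2. The idea of playing congruences at many primes against the growth of abelian functions is due to D. V. and G. V. Chudnovsky [3]. It was developed by Y. André [1] and J.-B. Bost [2]. In particular, Bost proved that a subspace of $\operatorname{Lie}A$ which is closed under $p$th powers for almost all $\mathfrak p$ is the Lie algebra of an abelian subvariety. M. Herblot [6] and Y. Tang [15] obtained related results under density hypotheses on the set of primes.

Those works concern one fixed subspace or formal subvariety, whereas the kernel of $\xi\mapsto\xi^{[p]}$ moves with $\mathfrak p$ in an unknown way. To deal with this we use an interpolation determinant in the sense of M. Laurent [7]. It is chosen so that its $\mathfrak p$-adic valuation can be computed in a basis adapted to $\mathfrak p$.

Section 2 contains the interpolation theorem which makes this determinant nonzero. The main case of Theorem 1.2 is treated in Section 3, and all the results above are deduced from it in Section 4.

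## 2. An interpolation theorem

In this section $B\subset\mathbb P^s$ is a complex abelian variety of dimension $b$ with origin $(1:0:\cdots:0)$. Let $U$ be the affine open subset $X_0\ne0$ of $B$, with coordinates $\mathbf x=(x_1,\dots,x_s)$, where $x_i=X_i/X_0$. Identify $\operatorname{Lie}B$ with $\mathbb C^b$. Fix $v\in\{1,\dots,b\}$ and put
$$y(z)=(z_1,\dots,z_v),\qquad\mu=v/b.$$

For positive integers $D$ and $L$, let $\mathcal E(D,L)$ be the space of functions on $U\times\mathbb C^v$ given by polynomials of degree at most $D$ in $\mathbf x$ and at most $L$ in $\mathbf Y=(Y_1,\dots,Y_v)$. Since $b$ of the $x_i$ are algebraically independent on $B$,
$$\dim\mathcal E(D,L)\ge\frac{D^bL^v}{b!\,v!}=\frac{(DL^\mu)^b}{b!\,v!}.\tag{2.1}$$
To $\Phi\in\mathcal E(D,L)$ we attach the function
$$\Phi^*(z)=\Phi(\mathbf x(\exp z),y(z)),$$
which is holomorphic near $z=0$.

The connected algebraic subgroups of $B\times\mathbb G_a^v$ are the products $B'\times W$, where $B'$ is an abelian subvariety and $W$ is a linear subspace of $\mathbb C^v$. We quote the zero estimate of P. Philippon [12, Théorème 2.1] for this group, for the single point $0$, and for derivations along the graph of $y$.

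**Lemma 2.1** (Philippon). *There is a constant $c_1\ge1$, depending only on $B\subset\mathbb P^s$, with the following property. Let $D,L,T$ be positive integers, and let $0\ne\Phi\in\mathcal E(D,L)$ be such that $\Phi^*$ vanishes at $0$ to order greater than $(b+v)T$. Then there is a connected algebraic subgroup $B'\times W\ne B\times\mathbb G_a^v$ such that*
$$T^k\le c_1D^{\,b-\dim B'}L^{\,v-\dim W},\tag{2.2}$$
*where $k$ is the codimension in $\mathbb C^b$ of $\{z\in\operatorname{Lie}B':y(z)\in W\}$.*

The next result is of the same kind as the interpolation lemmas of D. Masser [8] and S. Fischler [4]. We need two independent degrees, so we give a proof.

**Theorem 2.1.** *Suppose that*
$$\dim y(\operatorname{Lie}B')\ge\mu\dim B'\quad\text{for every abelian subvariety }B'\subseteq B.\tag{2.3}$$
*Then there is a constant $c\ge1$ such that the map*
$$\mathcal E(D,L)\to\mathbb C^{\binom{N+b}b},\qquad\Phi\mapsto\big(\partial_z^\alpha\Phi^*(0)\big)_{|\alpha|\le N},$$
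*is surjective for all positive integers $D,L,N$ with $L\le N$ and $DL^\mu\ge cN$.*

*Proof.* (i) Let $D_0,L$ be positive integers such that $Z:=D_0L^\mu\ge L$. We first show that
$$\operatorname{ord}_0\Phi^*\le c_2Z\quad\text{for all nonzero }\Phi\in\mathcal E(D_0,L),\tag{2.4}$$
where $c_2=(b+v)(c_1+1)$.

Suppose not. Then Lemma 2.1 applies with $T=\lfloor c_1Z\rfloor+1$. For the resulting subgroup put
$$k_1=b-\dim B',\qquad k_2=\dim\big(y(\operatorname{Lie}B')+W\big)-\dim W.$$
Then $k=k_1+k_2$, and (2.3) gives
$$v-\dim W\le k_2+v-\dim y(\operatorname{Lie}B')\le k_2+\mu k_1.$$
In particular $k\ge1$, because the subgroup is proper. Now (2.2) yields
$$T^k\le c_1Z^{k_1}L^{k_2}\le c_1Z^k.$$
Hence $T\le c_1Z$, a contradiction.

(ii) Addition on $B$ is a morphism, so there are polynomials $R_0,\dots,R_s$, of degree at most some $e\ge1$, such that $R_0(0,0)=1$ and
$$x_i(\exp(z+z'))=\frac{R_i(\mathbf x(\exp z),\mathbf x(\exp z'))}{R_0(\mathbf x(\exp z),\mathbf x(\exp z'))}\qquad(1\le i\le s)$$
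for small $z$ and $z'$. Take any
$$c>2e\,b!\,v!\,(c_2+1)^{b-1}.$$
Let $D,L,N$ be as in the theorem. Then $D\ge c$, so $D_0:=\lfloor D/e\rfloor\ge D/(2e)$. Thus
$$Z:=D_0L^\mu>b!\,v!\,(c_2+1)^{b-1}N\ge L.\tag{2.5}$$

Assume that the map is not surjective. Then there is a nonzero polynomial $P$ of degree $n\le N$ such that $P(\partial_z)\Psi^*(0)=0$ for all $\Psi\in\mathcal E(D,L)$. Let $P_n$ be its homogeneous part of degree $n$, and put
$$u(z,z')=R_0(\mathbf x(\exp z),\mathbf x(\exp z'))^{D_0}.$$
If $\Phi\in\mathcal E(D_0,L)$ and $z$ is small and fixed, then $z'\mapsto u(z,z')\Phi^*(z+z')$ has the form $\Psi^*$ with $\Psi\in\mathcal E(D,L)$. Applying $P(\partial_{z'})$ at $z'=0$, we get
$$u(z,0)\,P_n(\partial_z)\Phi^*(z)+\sum_{|\alpha|<n}u_\alpha(z)\,\partial_z^\alpha\Phi^*(z)=0,\tag{2.6}$$
where the $u_\alpha$ are holomorphic near $0$ and $u(0,0)=1$. Comparison of the terms of lowest degree in (2.6) shows that $P_n(\partial_z)$ annihilates the lowest homogeneous part of $\Phi^*$.

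Let $H(t)$ be the dimension of the space of forms of degree $t$ in $b$ variables, with $H(t)=0$ for $t<0$. The operator $P_n(\partial_z)$ maps the forms of degree $t$ onto those of degree $t-n$, since its transpose is multiplication by $P_n$. Its kernel in degree $t$ therefore has dimension $H(t)-H(t-n)$.

Filter $\mathcal E(D_0,L)$ by the order of vanishing of $\Phi^*$. By (2.4),
$$\dim\mathcal E(D_0,L)\le\sum_{0\le t\le c_2Z}\big(H(t)-H(t-n)\big)\le nH(\lfloor c_2Z\rfloor)\le N(c_2+1)^{b-1}Z^{b-1}.$$
Together with (2.1), this contradicts (2.5). $\square$

## 3. A special case of Theorem 1.2

In this section $B$ is an abelian variety of dimension $b$ over $K$, with an action $\iota:K\to\operatorname{End}_K(B)\otimes\mathbb Q$ of the whole field $K$. We call $(B,\iota)$ *irreducible* if its only $\iota$-stable abelian subvarieties defined over $K$ are $0$ and $B$.

**Proposition 3.1.** *Theorem 1.2 holds for every irreducible pair $(B,\iota)$, with $F=K$.*

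Let $d=[K:\mathbb Q]$, and let $\gamma,V,v$ be as in Section 1. We may assume $v\ge1$, and we put $\mu=v/b$. Since $\iota(\gamma)$ is semisimple,
$$\operatorname{Lie}B=V\oplus V',\qquad\text{where }V'=\operatorname{im}(\iota(\gamma)-\gamma).$$
Let $y$ be the projection onto $V$. Then
$$y\circ\iota(a)=a\,y\qquad(a\in K).\tag{3.1}$$
Fix an embedding $\overline K\subset\mathbb C$.

**Lemma 3.1.** *If $(B,\iota)$ is irreducible, then (2.3) holds.*

*Proof.* Every abelian subvariety $B'$ of $B_{\mathbb C}$ is defined over $\overline K$. Put
$$\delta(B')=\mu\dim B'-\dim y(\operatorname{Lie}B').$$
The Lie algebras of $B'+B''$ and $(B'\cap B'')^0$ are the sum and the intersection of those of $B'$ and $B''$. Hence
$$\delta(B'+B'')+\delta((B'\cap B'')^0)\ge\delta(B')+\delta(B'').$$
So the sum of two subvarieties maximizing $\delta$ also maximizes $\delta$, and there is a largest such subvariety $B_0$.

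As $y$ is defined over $K$, the function $\delta$ is invariant under $\operatorname{Gal}(\overline K/K)$. By (3.1) it is also invariant under the isogenies in $\iota(K^\times)$. Therefore $B_0$ is defined over $K$ and is $\iota$-stable, so it is $0$ or $B$. In both cases $\delta(B_0)=0$. $\square$

We now construct the determinant. Embed $B$ in $\mathbb P^s_K$ with origin $(1:0:\cdots:0)$, and define $U$ and $\mathbf x$ as in Section 2. Choose a basis $\partial_1,\dots,\partial_v$ of $V$ and a basis $\partial_{v+1},\dots,\partial_b$ of $V'$. These are derivations of $K[U]=K[\mathbf x]$. After multiplying them by a positive integer, we may assume that they preserve the subring $\mathcal O_K[\mathbf x]$.

Write $y(\xi)=\sum_{i\le v}y_i(\xi)\partial_i$, and extend each $\xi\in\operatorname{Lie}B$ to $K[U][\mathbf Y]$ by
$$\xi Y_i=y_i(\xi)\qquad(1\le i\le v).$$
The extended derivations commute, and the $\partial_j$ preserve $\mathcal O_K[\mathbf x,\mathbf Y]$. In the coordinates $z$ given by our basis we have $(\partial_j\Phi)^*=\partial\Phi^*/\partial z_j$.

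Let $L$ be a sufficiently large integer, and let $N\ge L\log L$ be an integer. With $c$ as in Theorem 2.1, put
$$M=\lceil\log L\rceil,\qquad D=\lceil cNL^{-\mu}\rceil.$$
Then
$$NL^{-\mu}\le D\le2cNL^{-\mu}\le N.\tag{3.2}$$
All implied constants in this section are independent of $L$ and $N$. Define
$$\Omega=\{\alpha\in\mathbb Z_{\ge0}^b:\ \alpha_1+\dots+\alpha_v+M(\alpha_{v+1}+\dots+\alpha_b)\le N\},\qquad n=|\Omega|.$$
Let $\beta$ and $\tau$ be the mean values over $\Omega$ of $\alpha_1$ and of $|\alpha|$ respectively. We claim that
$$\frac N{b+1}\le\beta\le\tau\le N\qquad\text{and}\qquad\tau\le v\beta+\frac NM.\tag{3.3}$$

To see this, let $\alpha_0\ge0$ be the slack in the inequality defining $\Omega$. By symmetry $\alpha_0,\alpha_1,\dots,\alpha_v$ all have mean $\beta$. For $j>v$, exchanging $\alpha_j$ with $\lfloor\alpha_1/M\rfloor$ while keeping $\alpha_1\bmod M$ fixed is an involution of $\Omega$. So $M\alpha_j$ has mean at most $\beta$. This gives $N\le(b+1)\beta$, and the other inequalities are immediate.

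By Lemma 3.1 and Theorem 2.1, there are monomials $\Phi_1,\dots,\Phi_n$, of degree at most $D$ in $\mathbf x$ and at most $L$ in $\mathbf Y$, such that
$$\Delta=\det\big(\partial^\alpha\Phi_i(0)\big)_{1\le i\le n,\ \alpha\in\Omega}\ne0.$$
Clearly $\Delta\in\mathcal O_K$.

**Lemma 3.2.** *We have*
$$\frac1n\log|\mathrm N_{K/\mathbb Q}\Delta|\le d\tau\Big(\log N-\frac\mu2\log L\Big)+O(N).\tag{3.4}$$

*Proof.* Fix an embedding $\sigma:K\to\mathbb C$. The exponential map of $B^\sigma$ is given by theta functions $(\theta_0:\cdots:\theta_s)$; see [9, Chapter I]. These are entire and satisfy $|\theta_i(z)|\le e^{O(1+|z|^2)}$. We normalize them by $\theta_0(0)=1$.

Multiply every $\Phi_i^*$ by $\theta_0^D$. The set $\Omega$ is closed under decreasing a coordinate, so by Leibniz's rule our matrix is multiplied by a unitriangular matrix. Hence
$$\sigma\Delta=\det\big(\partial_z^\alpha(\theta_0^D\Phi_i^*)(0)\big).$$

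Put $R=\sqrt{N/D}$, so that $1\le R\le L$ by (3.2). The function $\theta_0^D\Phi_i^*$ is entire, and on the polydisc of radius $R$ it is bounded by $e^{O(DR^2)}R^L=e^{O(N)}$. Cauchy's inequality and $\alpha!\le N^{|\alpha|}$ give
$$|\partial_z^\alpha(\theta_0^D\Phi_i^*)(0)|\le(ND)^{|\alpha|/2}e^{O(N)}.$$
Since $\log n=O(\log N)$, expanding the determinant yields
$$\frac1n\log|\sigma\Delta|\le\frac\tau2\log(ND)+O(N).$$
Now use (3.2) and sum over $\sigma$. $\square$

Put $\kappa_{\mathfrak p}=v-\rho_{\mathfrak p}$ if $\mathfrak p$ has degree one, and $\kappa_{\mathfrak p}=v$ otherwise.

**Lemma 3.3.** *There is a constant $p_0$, independent of $L$ and $N$, such that for every $\mathfrak p$ lying over a prime $p>\max(p_0,M)$ we have*
$$\frac1n\operatorname{ord}_{\mathfrak p}\Delta\ge\kappa_{\mathfrak p}\Big(\frac\beta p-1\Big)\tag{3.5}$$
*and*
$$\frac1n\operatorname{ord}_{\mathfrak p}\Delta\ge\frac\tau p-b-L.\tag{3.6}$$

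*Proof.* Let $\mathcal O$ be the local ring of $\mathcal O_K$ at $\mathfrak p$. We choose $p_0$ so that the following hold for $p>p_0$.

* The prime $p$ does not divide the discriminant of $\mathbb Z[\gamma]$. Thus $p$ is a uniformizer of $\mathcal O$, and $\gamma$ generates the residue field.
* The closure $\mathcal B$ of $B$ in $\mathbb P^s_{\mathcal O}$ is an abelian scheme, and $\partial_1,\dots,\partial_b$ form a basis of $\operatorname{Lie}\mathcal B$.
* The reductions of $\partial_1,\dots,\partial_v$ form a basis of $V_{\mathfrak p}$.

We first check that $V_{\mathfrak p}$ has a subspace of dimension $\kappa_{\mathfrak p}$ on which
$$y(\xi^{[p]})=0.\tag{3.7}$$
If $\mathfrak p$ has degree one, take the kernel of $\xi\mapsto\xi^{[p]}$. Suppose that $\mathfrak p$ has larger degree, and let $\xi\in V_{\mathfrak p}$. Endomorphisms commute with the $p$th power map, so (3.1) gives
$$\gamma\,y(\xi^{[p]})=y\big((\iota(\gamma)\xi)^{[p]}\big)=y\big((\gamma\xi)^{[p]}\big)=\gamma^p\,y(\xi^{[p]}).$$
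Since $\gamma^p\not\equiv\gamma\pmod{\mathfrak p}$, equation (3.7) holds on all of $V_{\mathfrak p}$.

Choose a basis $\xi_1,\dots,\xi_v$ of $\mathcal O\partial_1+\dots+\mathcal O\partial_v$ whose first $\kappa_{\mathfrak p}$ members satisfy (3.7) after reduction. Put $\xi_j=\partial_j$ for $j>v$. For each $j$ let $\eta_j\in\operatorname{Lie}\mathcal B$ be a lift of $(\xi_j\bmod\mathfrak p)^{[p]}$, and consider the operator
$$\Theta_j=\xi_j^{\,p}-\eta_j$$
on $\mathcal O[\mathbf x,\mathbf Y]$. Modulo $p$ it is a derivation which kills each $x_i$ and sends $Y_i$ to $-y_i(\eta_j)$. Therefore
$$\Theta_j=pS_j-\sum_{i=1}^vy_i(\eta_j)\frac\partial{\partial Y_i},\tag{3.8}$$
where $S_j$ is an $\mathcal O$-linear endomorphism of $\mathcal O[\mathbf x,\mathbf Y]$ which does not raise the degree in $\mathbf Y$.

This has two consequences. First, if $j\le\kappa_{\mathfrak p}$, then $p\mid y_i(\eta_j)$ for all $i$, so the image of $\Theta_j$ is divisible by $p$. Second, the sum in (3.8) lowers the degree in $\mathbf Y$. Hence any product of $q\ge L$ of the operators $\Theta_1,\dots,\Theta_b$ sends a polynomial of degree at most $L$ in $\mathbf Y$ to a multiple of $p^{q-L}$.

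For $\alpha\in\Omega$ define
$$Q_\alpha=\prod_{j=1}^b\Theta_j^{\lfloor\alpha_j/p\rfloor}\,\xi_j^{\,\alpha_j-p\lfloor\alpha_j/p\rfloor}.$$
All the factors commute, so the two observations give
$$\operatorname{ord}_{\mathfrak p}Q_\alpha\Phi_i(0)\ge\max\bigg(\sum_{j\le\kappa_{\mathfrak p}}\Big\lfloor\frac{\alpha_j}p\Big\rfloor,\ \sum_{j\le b}\Big\lfloor\frac{\alpha_j}p\Big\rfloor-L\bigg).\tag{3.9}$$

In the polynomial ring $\mathcal O[\partial_1,\dots,\partial_b]$, give $\partial_j$ weight $1$ for $j\le v$ and weight $M$ for $j>v$. The polynomials of weight at most $N$ form a free $\mathcal O$-module, with bases $(\partial^\alpha)_{\alpha\in\Omega}$ and $(\xi^\alpha)_{\alpha\in\Omega}$. Each $\eta_j$ has weight at most $M<p$, so $Q_\alpha$ equals $\xi^\alpha$ plus terms of lower weight. Thus $(Q_\alpha)_{\alpha\in\Omega}$ is a third basis.

It follows that $\Delta$ is a unit of $\mathcal O$ times $\det(Q_\alpha\Phi_i(0))$. Averaging (3.9) over $\alpha\in\Omega$, we obtain (3.5) and (3.6). $\square$

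*Proof of Proposition 3.1.* Put
$$\Sigma=\sum_{\substack{N/L<\mathrm N\mathfrak p\le N\\ \deg\mathfrak p=1}}\rho_{\mathfrak p}\,w(\mathfrak p).$$
For primes $p>\max(p_0,M)$ we use (3.6) when $p\le N/L$, and (3.5) when $N/L<p\le N$. At all other primes we use $\operatorname{ord}_{\mathfrak p}\Delta\ge0$. Recall that $\sum_{\mathfrak p\mid p}\log\mathrm N\mathfrak p=d\log p$ for unramified $p$, and that
$$\sum_{p\le X}\frac{\log p}p=\log X+O(1),\qquad\sum_{p\le X}\log p=O(X).$$
The terms $-\kappa_{\mathfrak p}$ in (3.5) and $-b-L$ in (3.6) contribute $O(N)$ in total. Omitting the primes $p\le\max(p_0,M)$ costs $O(N\log M)$. Therefore
$$\frac1n\log|\mathrm N_{K/\mathbb Q}\Delta|\ge d\tau\log\frac NL+\beta\,(dv\log L-\Sigma)-O(N\log M).$$

Comparing this with (3.4), and then using (3.3) and $M\ge\log L$, we get
$$\begin{aligned}\beta\,(dv\log L-\Sigma)&\le d\tau\Big(1-\frac\mu2\Big)\log L+O(N\log M)\\&\le dv\beta\Big(1-\frac\mu2\Big)\log L+O(N\log M).\end{aligned}$$
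Since $\beta\ge N/(b+1)$ and $\mu=v/b$, it follows that
$$\Sigma\ge\frac{dv^2}{2b}\log L-O(\log\log L).\tag{3.10}$$

Now let $3\le\lambda\le x$. For bounded $\lambda$, inequality (1.6) holds once $C$ is large enough, so we may assume that $\lambda$ is large. Take
$$N=\lfloor x\rfloor,\qquad L=\Big\lfloor\frac\lambda{2\log\lambda}\Big\rfloor.$$
Then $L\log L\le N$, $N/L\ge x/\lambda$ and $\log L=\log\lambda-O(\log\log\lambda)$. So (3.10) implies (1.6). $\square$

## 4. Proofs of Theorems 1.1–1.2 and Corollaries 1.1–1.3

*Proof of Theorem 1.2.* (i) Suppose first that $F=K$. Let $A'$ be an $\iota$-stable abelian subvariety defined over $K$. By Poincaré's reducibility theorem there is a projector $\pi\in\operatorname{End}_K(A)\otimes\mathbb Q$ onto $A'$. Let $(e_i)$ and $(e_i^*)$ be bases of $K/\mathbb Q$ which are dual for the trace form. Then $\sum_ie_ie_i^*=1$, and
$$\sum_i\iota(e_i)\,\pi\,\iota(e_i^*)$$
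is a projector onto $A'$ which commutes with $\iota(K)$. By induction on the dimension, $(A,\iota)$ is isogenous over $K$ to a product of irreducible pairs $(B_j,\iota_j)$.

Let $b_j=\dim B_j$, and let $v_j$ be the dimension of the space $V$ for $B_j$. Then $g=\sum b_j$ and $v=\sum v_j$. For all but finitely many $\mathfrak p$ of degree one, $\rho_{\mathfrak p}$ is the sum of the corresponding ranks for the $B_j$. The Cauchy–Schwarz inequality gives
$$\sum_j\frac{v_j^2}{b_j}\ge\frac{v^2}g.$$
Hence (1.6) follows on adding the inequalities given by Proposition 3.1.

(ii) In general let $m=[K:F]$. An $F$-basis of $K$ gives an embedding $K\to M_m(F)$, and hence an action of $K$ on $B=A^m$. For all but finitely many $\mathfrak p$ of degree one, the following hold: $p$ is unramified in $K$, the ring $\mathcal O_F$ acts on $\operatorname{Lie}A_{\mathfrak p}$ through $\iota$, and
$$\operatorname{Lie}B_{\mathfrak p}=\mathcal O_K\otimes_{\mathcal O_F}\operatorname{Lie}A_{\mathfrak p},$$
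with the $p$th power map acting on the second factor.

The rings $\mathcal O_F/p$ and $\mathcal O_K/p$ are products of fields, so each eigenspace is isomorphic to the corresponding quotient. Since $\mathcal O_K/\mathfrak p=\mathbb F_p$, we obtain
$$V_{\mathfrak p}(B)\cong(\mathcal O_K/\mathfrak p)\otimes_{\mathcal O_K}\operatorname{Lie}B_{\mathfrak p}\cong(\mathcal O_K/\mathfrak p)\otimes_{\mathcal O_F}\operatorname{Lie}A_{\mathfrak p}\cong V_{\mathfrak p}(A),$$
compatibly with the $p$th power maps. Thus $A$ and $B$ have the same $v$, and the same $\rho_{\mathfrak p}$ for almost all $\mathfrak p$ of degree one. Part (i) applies to $B$, and
$$\frac{[K:\mathbb Q]\,v^2}{2mg}=\frac{[F:\mathbb Q]\,v^2}{2g}.$$
This proves (1.6). $\square$

*Proof of Theorem 1.1.* Take $F=\mathbb Q$ in Theorem 1.2. Then $v=g$ and $\rho_{\mathfrak p}=r_{\mathfrak p}$. The primes of degree greater than one contribute nonnegative terms to (1.3). $\square$

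*Proof of Corollary 1.1.* We have $r_{\mathfrak p}\le g$ for all $\mathfrak p$. So (1.2) and (1.3) give
$$(g-h)\sum_{\substack{x/\lambda<\mathrm N\mathfrak p\le x\\ r_{\mathfrak p}>h}}w(\mathfrak p)\ge\Big(\frac g2-h\Big)\log\lambda-O(\log\log\lambda).\tag{4.1}$$
The choice $\lambda=x$ yields (1.4).

Now take $h=\lceil g/2\rceil-1$, and fix $\lambda$ so large that the sum in (4.1) is at least 1 for all $x\ge\lambda$. Each term of that sum is at most $\lambda(\log x)/x$. Hence it has at least $x/(\lambda\log x)$ terms, which proves (1.5). $\square$

*Proof of Corollary 1.2.* For all but finitely many $p$, the given matrix is the Cartier–Manin matrix of the curve $Y^2=f(X)$ over $\mathbb F_p$; see [16]. Its rank is the number $r_p$ attached to the Jacobian of the curve. Apply (1.5) with $K=\mathbb Q$. $\square$

*Proof of Corollary 1.3.* Apply Theorem 1.2 with $\lambda=x$, both to $\iota$ and to its composite with the nontrivial automorphism of $F$. The two eigenspaces have dimensions $s$ and $t$. For almost all $\mathfrak p$ of degree one their direct sum is $\operatorname{Lie}A_{\mathfrak p}$, so the two ranks add up to $r_{\mathfrak p}$. Hence
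$$\sum_{\mathrm N\mathfrak p\le x}r_{\mathfrak p}\,w(\mathfrak p)\ge\frac{s^2+t^2}{s+t}\log x-O(\log\log x).$$
Subtracting this from $g$ times (1.2) gives (1.7). $\square$
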